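\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{theorem}

\def\fraka{{\mathfrak a}}
\def\frakb{{\mathfrak b}}
\def\frakc{{\mathfrak c}}
\def\frakd{{\mathfrak d}}
\def\frakf{{\mathfrak f}}
\def\frakp{{\mathfrak p}}
\def\frakq{{\mathfrak q}}
\def\calD{{\mathcal D}}
\def\calE{{\mathcal E}}
\def\calF{{\mathcal F}}
\def\calG{{\mathcal G}}
\def\calM{{\mathcal M}}
\def\calO{{\mathcal O}}
\def\calQ{{\mathcal Q}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\def\bar{\overline}
\def\to{\longrightarrow}
\def\ge{\geqslant}
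\def\le{\leqslant}
\def\Proj{\operatorname{Proj}}
\def\Spec{\operatorname{Spec}}

\begin{document}
\title[Nef divisors and F-regular type]{Nef divisors, reduction modulo $p$, and rings of F-regular type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This paper concerns the geometric meaning of F-regular type for graded rings that need not be $\QQ$-Gorenstein. The central result is that, on Frobenius split varieties, nef line bundles stay nef under reduction modulo $p$. It answers a question of Schwede and Smith for varieties with nef anticanonical divisor, in every dimension and with no smoothness assumption.

A $\QQ$-Gorenstein ring of characteristic zero is of F-regular type precisely when it is log terminal. Homogeneous coordinate rings of varieties of higher Picard number are rarely $\QQ$-Gorenstein, and for them the expected statement is global. A normal standard graded ring $R$ is of F-regular type if and only if $X=\Proj R$ is of globally F-regular type \cite{Smith}. Schwede and Smith \cite{SS} proved that varieties of Fano type are of globally F-regular type, and that globally F-regular varieties of characteristic $p$ are of Fano type. They asked, in \cite[Question~7.1]{SS}, whether a variety of globally F-regular type must be of Fano type. The boundary divisors produced by their argument depend on $p$, so it is not even clear that $-K_X$ is big.

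The answer is affirmative for surfaces \cite{GT,HP,Okawa}, and for Mori dream spaces by a theorem of Gongyo, Okawa, Sannai, and Takagi \cite{GOST}. Ajit and Apsley \cite{AA} have shown that the local form of the question amounts to a lower bound on F-signatures that is independent of $p$; see also \cite{LP}. Closest to the present work is the following theorem of Cascini, Kawakami, and Takagi:

\begin{theorem}\cite{CKT}
Let $X$ be a smooth complex projective threefold of globally F-regular type. If $-K_X$ is nef, then it is big.
\end{theorem}

Theorem~\ref{thm:fano} removes the restrictions on dimension and singularities, and allows a boundary: \emph{a projective pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef is of globally F-regular type if and only if it is klt and $-(K_X+\Delta)$ is big.} The question of Schwede and Smith is thereby answered whenever $-K_X$ has a minimal model, for instance for all klt Calabi-Yau pairs of dimension at most five. We do not settle it for arbitrary varieties.

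For an illustration, take a general hypersurface $X\subset\PP^{m-1}\times\PP^{n-1}$ of bidegree $(d,e)>(0,0)$, where $m,n\ge3$. Its anticanonical bundle $\calO_X(m-d,n-e)$ is nef when $d\le m$ and $e\le n$. Kurano, Sato, Singh, and Watanabe \cite[Theorem~3.1]{KSSW} computed local cohomology to show that the diagonal subalgebras defining $X$ are of F-regular type exactly when both inequalities are strict. In the nef range, this says that $-K_X$ has positive top self-intersection. By Corollary~\ref{cor:graded}, the same numerical criterion holds for every normal standard graded ring whose $\Proj$ is klt with nef anticanonical divisor.

The obstacle to proving this is that nefness is not an open condition. Langer \cite{Langer:foliations} gave examples of nef line bundles in characteristic zero that are not nef modulo infinitely many primes, and once nefness is lost, bigness can no longer be read off from intersection numbers. Theorem~\ref{thm:nef} excludes this behavior for Frobenius split reductions. It also excludes it, with no splitting hypothesis, for every nef line bundle on a klt variety with nef anticanonical divisor, and so in particular on a Calabi-Yau variety. One consequence is that nefness of the anticanonical divisor is Zariski open in smooth projective families of characteristic zero. These statements would be immediate for semiample divisors, but the divisors in question need not be semiample, and are not known in general to have an effective multiple.

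All of this comes from a gap theorem in characteristic $p$, Theorem~\ref{thm:gap}: if $L+\epsilon H$ is nef, for an $\epsilon$ depending only on numerical data, then $L$ is nef. We measure sheaves by their slopes along a subvariety $Z$ on which $L$ fails to be nef. Using Frobenius, we then enclose $Z$ in subvarieties of bounded degree and ever smaller dimension, which is absurd. Several known devices enter: the F-threshold cutting of Cascini, Tanaka, and Xu \cite{CTX}, F-adjunction \cite{Schwede}, the global generation of Frobenius direct images \cite{Keeler,Mustata}, and bend-and-break on quotients by foliations \cite{SB,Langer:foliations}.

Notation and facts about slopes are collected in Section~\ref{section:prelim}. The results in characteristic zero are derived in Section~\ref{section:anticanonical} from the gap theorem. Section~\ref{section:cotangent} contains an estimate for cotangent sheaves, and Section~\ref{section:gap} the proof of the gap theorem.

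\section{Preliminaries}
\label{section:prelim}

Varieties are integral, and are defined over algebraically closed fields. A \emph{pair} $(X,\Delta)$ is a normal variety $X$ together with a $\QQ$-divisor $\Delta\ge0$. A normal projective variety $X$ is of \emph{Fano type} if $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample for some $\Delta$. A normal ring $R$ is of \emph{klt type} if $(\Spec R,\Delta)$ is klt for some $\Delta$.

In characteristic $p$, the letter $q$ denotes a power of $p$, and $F_q$ the corresponding iterate of the absolute Frobenius. A variety $X$ is \emph{F-split} if $\calO_X\to F_{p*}\calO_X$ splits. A pair $(X,\Delta)$ is \emph{globally F-regular} if, for each divisor $D\ge0$, the map
\[
\calO_X\to F_{q*}\calO_X\big(\lceil(q-1)\Delta\rceil+D\big)
\]
splits for some $q>1$. It is \emph{strongly F-regular} if this holds on affine open sets.

Data of finite type in characteristic zero can be defined over a finitely generated $\ZZ$-subalgebra $A$ of the ground field. For a closed point $\mu\in\Spec A$, a subscript $\mu$ denotes the geometric fiber over $\mu$. A property holds for \emph{general} $\mu$ if it holds at all closed points of a dense open subset of $\Spec A$. A pair is of \emph{globally F-regular type} if $(X_\mu,\Delta_\mu)$ is globally F-regular for a Zariski dense set of $\mu$, and rings of \emph{F-regular type} are defined in the same way. These notions do not change when $A$ is enlarged. We use the following known results.

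\begin{theorem}
\label{thm:known}
Let $(X,\Delta)$ be a projective pair such that $K_X+\Delta$ is $\QQ$-Cartier.
\begin{enumerate}
\item In characteristic $p$, if $(X,\Delta)$ is globally F-regular, then $-(K_X+\Delta)$ is big.
\item In characteristic zero, if $(X,\Delta)$ is klt, then $(X_\mu,\Delta_\mu)$ is strongly F-regular for general $\mu$. Conversely, strong F-regularity for a dense set of $\mu$ implies that $(X,\Delta)$ is klt.
\item In characteristic zero, if $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample, then $(X_\mu,\Delta_\mu)$ is globally F-regular for general $\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
Statements (1) and (3) come from \cite[Theorems~4.3 and~5.1]{SS}. The two directions of (2) are in \cite{Takagi} and \cite{HW} respectively.
\end{proof}

Now let $Z$ be a normal projective variety of dimension $d\ge1$ and characteristic $p$. Fix an ample $\QQ$-divisor $P$ on $Z$, and let $\deg D$ be a fixed positive multiple of $D\cdot P^{d-1}$. Slopes and Harder-Narasimhan filtrations of coherent sheaves are taken with respect to $\deg$, after discarding torsion; they are not affected by closed sets of codimension two. The extreme slopes of $\calG$ are denoted $\mu_{\min}(\calG)$ and $\mu_{\max}(\calG)$, with $\mu_{\min}(\calG)=\infty$ if $\calG$ is torsion. A sheaf is \emph{strongly semistable} if all of its Frobenius pullbacks are semistable.

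\begin{theorem}
\label{thm:langer}
Let $\calG$ be a coherent sheaf on $Z$.
\begin{enumerate}
\item For $q\gg0$, the Harder-Narasimhan filtration of $F_q^*\calG$ has strongly semistable quotients.
\item Tensor products of strongly semistable sheaves are strongly semistable.
\end{enumerate}
\end{theorem}

\begin{proof}
For smooth varieties with nef polarizations, these are \cite[Theorems~2.7 and~6.1]{Langer:annals}; the second goes back to \cite{RR}. In general, pull back to a smooth projective generically \'etale alteration of $Z$ \cite{deJong}, polarized by the pullback of $P$. Exceptional divisors have degree zero, and Harder-Narasimhan filtrations commute with such a pullback by Galois descent.
\end{proof}

The sequence $\mu_{\min}(F_q^*\calG)/q$ is nonincreasing. Following \cite{Langer:annals}, we work with its limit
\[
\ell(\calG)=\lim_{q\rightarrow\infty}\mu_{\min}(F_q^*\calG)/q\,.
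\]
It depends only on $\calG$ modulo torsion. One has $\ell(F_q^*\calG)=q\,\ell(\calG)$, and $\ell(\calG)=\deg\calG$ for $\calG$ torsion-free of rank one.

\begin{lemma}
\label{lem:slopes}
The following hold for coherent sheaves on $Z$.
\begin{enumerate}
\item If $\calG$ has a nonzero map to a torsion-free sheaf $\calQ$, then $\ell(\calG)\le\mu_{\max}(\calQ)$.
\item If $\calG\to\calG'$ is generically surjective, then $\ell(\calG')\ge\ell(\calG)$. In particular, $\ell$ never takes the value $-\infty$.
\item If $\calG'\to\calG\to\calG''\to0$ is exact, then $\ell(\calG)\ge\min\{\ell(\calG'),\ell(\calG'')\}$.
\item $\ell(\calG\otimes\calG')\ge\ell(\calG)+\ell(\calG')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first three inequalities are standard for $\mu_{\min}$. They pass to $\ell$, since $\ell\le\mu_{\min}$ and $F_q^*$ is right exact. Every coherent sheaf is a quotient of a sum of line bundles, which gives the last assertion of (2). Finally, (4) follows from Theorem~\ref{thm:langer}.
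\end{proof}

\section{Varieties with nef anticanonical divisor}
\label{section:anticanonical}

The ground field has characteristic zero throughout this section. The first theorem rests on Theorem~\ref{thm:gap}, whose proof occupies Sections~\ref{section:cotangent} and~\ref{section:gap}.

\begin{theorem}
\label{thm:nef}
Let $L$ be a nef Cartier divisor on a projective variety $X$. Then:
\begin{enumerate}
\item For general $\mu$, if $X_\mu$ is F-split, then $L_\mu$ is nef.
\item If there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef, then $L_\mu$ is nef for general~$\mu$. In particular, $-(K_X+\Delta)$ itself is nef for general $\mu$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{thm:fano}
Let $(X,\Delta)$ be a projective pair such that $-(K_X+\Delta)$ is $\QQ$-Cartier and nef. The following are equivalent:
\begin{enumerate}
\item $(X,\Delta)$ is of globally F-regular type;
\item $(X,\Delta)$ is klt, and $-(K_X+\Delta)$ is big;
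\item $(X_\mu,\Delta_\mu)$ is globally F-regular for general $\mu$.
\end{enumerate}
When these hold, $X$ is of Fano type.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:nef}]
We may assume that $n=\dim X$ is positive. Choose a very ample divisor $H$ such that $H+L$ and $H-L$ are ample, and let $\epsilon$ be the rational number given by Theorem~\ref{thm:gap} for $v=H^n$ and $c=1$. The $\QQ$-divisor $L+\epsilon H$ is ample. Ampleness and very ampleness are open conditions, so all of this persists for general $\mu$. We may also assume that $X_\mu$ is integral, of degree $v$, and of characteristic $p\ge\max\{5,n^2\}$.

If $X_\mu$ is F-split, there is a surjection $F_{p*}\calO_{X_\mu}\to\calO_{X_\mu}$. Theorem~\ref{thm:gap}, with $\calM=\calO_{X_\mu}$ and $a=0$, then proves (1).

For (2), choose $m\ge1$ such that $m(K_X+\Delta)$ is Cartier. For general $\mu$, the pair $(X_\mu,\Delta_\mu)$ is strongly F-regular and $p$ does not divide $m$. Take $q_0>1$ to be a power of $p$ with $q_0\equiv1\bmod m$, and set
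\[
\calM=\calO_{X_\mu}\big((1-q_0)(K_{X_\mu}+\Delta_\mu)\big)\,.
\]
Strong F-regularity implies that the trace map $F_{q_0*}\calM\to\calO_{X_\mu}$ is surjective; see \cite{Schwede}. In the special case $L=-m(K_X+\Delta)$, Theorem~\ref{thm:gap} applies with $a=1/m$. Thus $\calM$ is nef for general $\mu$. For arbitrary $L$, the theorem now applies with $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fano}]
Assume (1). The pair is klt by Theorem~\ref{thm:known}~(2). Let $L$ be a positive Cartier multiple of $-(K_X+\Delta)$, and set $n=\dim X$. For a dense set of $\mu$, the variety $X_\mu$ is F-split, and $L_\mu$ is big by Theorem~\ref{thm:known}~(1). By Theorem~\ref{thm:nef}~(1), we can choose $\mu$ in this set so that $L_\mu$ is also nef, and so that $L_\mu^n=L^n$. Then $L^n>0$, so the nef divisor $L$ is big. This proves (2).

Assume (2). By Kodaira's lemma, there is a $\QQ$-Cartier divisor $E\ge0$ such that $(X,\Delta+E)$ is klt and $-(K_X+\Delta+E)$ is ample. Hence $X$ is of Fano type, and (3) follows from Theorem~\ref{thm:known}~(3). Evidently (3) implies (1).
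\end{proof}

\begin{corollary}
\label{cor:graded}
Let $R$ be a normal standard graded domain of dimension $n+1\ge2$, and suppose that $X=\Proj R$ has a nef $\QQ$-Cartier anticanonical divisor. The following are equivalent:
\begin{enumerate}
\item $R$ is of F-regular type;
\item $X$ is klt and $(-K_X)^n>0$;
\item $R$ is of klt type.
\end{enumerate}
\end{corollary}

\begin{proof}
If $R_\mu$ is F-regular, then it is strongly F-regular by \cite{LS}, and $X_\mu$ is globally F-regular by \cite[Theorem~3.10]{Smith}. So (1) implies (2) by Theorem~\ref{thm:fano}. Given (2), the variety $X$ is of Fano type. Adding a general ample $\QQ$-divisor to the boundary, we obtain a klt pair with $K_X+\Delta\sim_\QQ-\delta H$, where $H$ is a hyperplane section and $\delta>0$. The cone over this pair is klt by \cite[Lemma~3.1]{Kollar:sing}, which gives (3). Lastly, (3) implies (1) by \cite{Takagi}.
\end{proof}

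It is enough for the anticanonical divisor to become nef on a birational model:

\begin{corollary}
\label{cor:model}
Let $X$ be a normal projective variety of globally F-regular type. Then $X$ is of Fano type under either of the following hypotheses:
\begin{enumerate}
\item There is a birational map $X\dashrightarrow Y$ to a normal projective variety, whose inverse contracts no divisor, such that $-K_Y$ is $\QQ$-Cartier and nef, and $H^0(X,-mK_X)=H^0(Y,-mK_Y)$ for all sufficiently divisible $m$.
\item There is a klt pair $(X,B)$ with $K_X+B\sim_\QQ0$, and $\dim X\le5$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Outside a set of codimension two, $Y$ is isomorphic to an open subset of $X$. Hence $Y$ is of globally F-regular type. By Theorem~\ref{thm:fano}, it is klt and $-K_Y$ is big, so $-K_Y$ is semiample by the base point free theorem. A general section of $-mK_Y$, for $m$ large and divisible, defines a klt pair $(Y,B_Y)$ with $K_Y+B_Y\sim_\QQ0$. The same section defines $B\ge0$ on $X$ with $K_X+B\sim_\QQ0$. The two pairs have the same discrepancies, so $(X,B)$ is klt. Since $B$ is big, we may write $B\sim_\QQ P+E$ with $P$ ample and $E\ge0$. The boundary $(1-\delta)B+\delta E$, for small $\delta>0$, shows that $X$ is of Fano type.

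(2) Let $(X',B')$ be a small $\QQ$-factorialization of $(X,B)$, which exists by \cite{BCHM}. For small rational $\delta>0$, the pair $(X',(1+\delta)B')$ is klt, and
\[
K_{X'}+(1+\delta)B'\ \sim_\QQ\ \delta B'\ \sim_\QQ\ -\delta K_{X'}\,.
\]
A klt pair of dimension at most five whose log canonical class is effective has a log minimal model \cite{Birkar:models}. This model satisfies the hypothesis of (1).
\end{proof}

\begin{remark}
The bound on the dimension in (2) is used only for the existence of a log minimal model. Also, (1) is a necessary condition for $X$ to be of Fano type, by \cite{BCHM}.
\end{remark}

Our last application does not mention Frobenius.

\begin{corollary}
\label{cor:open}
Let $X\to S$ be a smooth projective morphism with geometrically connected fibers, where $S$ is a Noetherian scheme over $\QQ$. The set of points of $S$ over which the anticanonical divisor of the fiber is nef is open. Within this set, the locus over which a given line bundle $L$ on $X$ is nef is open as well.
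\end{corollary}

\begin{proof}
Let $T\subseteq S$ be the set over which both divisors are nef. It suffices to prove that $T$ is open, since $L$ may be trivial. As ampleness is open, nefness is stable under generization. So we need only show that, if $S$ is affine and integral with generic point in $T$, then $T$ contains a nonempty open set. The family and the line bundle descend to a finitely generated $\ZZ$-subalgebra $A$ of $\calO(S)$. By Theorem~\ref{thm:nef}~(2), both divisors are nef at all closed points of a dense open set $U\subseteq\Spec A$, and hence, by generization, at all points of $U$. The preimage of $U$ in $S$ is contained in $T$.
\end{proof}

\section{Slopes of cotangent sheaves}
\label{section:cotangent}

We keep the notation for slopes from Section~\ref{section:prelim}. The next proposition is a quantitative form of Miyaoka's generic semipositivity argument, along the lines of Shepherd-Barron \cite{SB} and Langer \cite{Langer:foliations}. It uses the theorem of Miyaoka and Mori:

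\begin{theorem}\cite[Theorem~II.5.8]{Kollar:curves}
\label{thm:MM}
Let $Y$ be a projective variety, $M$ a nef divisor, and $C$ a complete curve in the smooth locus of $Y$ with $K_Y\cdot C<0$. Then $Y$ contains a rational curve $\Gamma$ with
\[
M\cdot\Gamma\le2\dim Y\,\frac{M\cdot C}{-K_Y\cdot C}\,.
\]
\end{theorem}

\begin{proposition}
\label{prop:cotangent}
Let $Z$ be a normal projective variety of dimension $d\ge1$ and characteristic $p\ge\max\{5,d^2\}$. For every ample Cartier divisor $M$ on $Z$, one has
\[
\ell(\Omega_Z)\ge-\max\{\deg K_Z,\ 4d\deg M\}\,.
\]
\end{proposition}

\begin{proof}
Sheaves will be considered on the smooth locus of $Z$. Let $T$ be the tangent sheaf. Choose $q$ such that the Harder-Narasimhan filtration
\[
0=\calE_0\subset\calE_1\subset\dots\subset\calE_m=F_q^*T
\]
has strongly semistable quotients, and write their slopes as $q\lambda_1>\dots>q\lambda_m$. Then $\ell(T)=\lambda_m$ and $\ell(\Omega_Z)=-\lambda_1$. Suppose that
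\[
\lambda_1>\deg K_Z\qquad\text{ and }\qquad\lambda_1>4d\deg M\,.
\]
Since $-\deg K_Z\le(d-1)\lambda_1+\lambda_m$, we have $-\lambda_m<d\lambda_1$. Let $i$ be the least index such that $i=m$ or $\lambda_i-\lambda_{i+1}\ge\lambda_1/d$. As $i\le d$, we have $\lambda_i>0$.

We claim that $\calE_i=F_q^*\calF$ for a saturated subsheaf $\calF\subseteq T$ that is closed under brackets and $p$-th powers. This is clear if $i=m$, so assume $i<m$. Suppose $\calE_i$ has been descended to a saturated subsheaf $\calE\subset F_{q'}^*T$, where $q'\ge p$. The canonical connection on $F_{q'}^*T$ induces a linear map
\[
\calE\otimes T\to F_{q'}^*T/\calE\,.
\]
The source has $\ell\ge q'\lambda_i+\lambda_m$, and the target has $\mu_{\max}\le q'\lambda_{i+1}$. Since
\[
q'(\lambda_i-\lambda_{i+1})\ge d\lambda_1>-\lambda_m\,,
\]
the map is zero by Lemma~\ref{lem:slopes}~(1). By Cartier descent \cite[Theorem~5.1]{Katz}, the sheaf $\calE$ descends one step further. We eventually reach $\calF\subset T$ with $\ell(\calF)=\lambda_i$ and $\mu_{\max}(T/\calF)\le\lambda_{i+1}$. Both $2\lambda_i$ and $p\lambda_i$ exceed $\lambda_{i+1}$. Hence the bracket $\calF\otimes\calF\to T/\calF$ vanishes, and then so does the $p$-th power map $F_p^*\calF\to T/\calF$. This proves the claim. Note that $\deg\calF\ge\lambda_1$, because $\lambda_1,\dots,\lambda_i$ are positive.

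Let $\pi\colon Z\to Y$ be the quotient by $\calF$. Then $Y$ is normal and projective, $\calO_Z^p\subseteq\calO_Y\subseteq\calO_Z$, and
\[
\pi^*K_Y\sim K_Z-(p-1)c_1(\calF)
\]
outside a set of codimension two \cite[Corollary~3.4]{Ekedahl}. Thus $-\deg\pi^*K_Y>(p-2)\lambda_1$. The $p$-th powers of the local equations of $M$ define an ample Cartier divisor $M_Y$ on $Y$ with $\pi^*M_Y=pM$. Apply Theorem~\ref{thm:MM} to the image of a general complete intersection curve for the polarization of $Z$. We obtain a curve $\Gamma\subseteq Y$ with
\[
M_Y\cdot\Gamma\ \le\ \frac{2dp\deg M}{(p-2)\lambda_1}\ <\ \frac{p}{2(p-2)}\ <\ 1\,.
\]
This is impossible, since $M_Y$ is ample and Cartier.
\end{proof}

\section{Nef thresholds}
\label{section:gap}

This section contains the proof of the gap theorem. The variety in its statement need not be normal, and the constant $\epsilon$ is effective.

\begin{theorem}
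\label{thm:gap}
Given positive integers $n$, $v$, and $c$, there is a rational number $\epsilon>0$ with the following property. Let $X$ be a projective variety of dimension $n$ and characteristic $p\ge\max\{5,n^2\}$. Let $H$ and $L$ be Cartier divisors on $X$, and assume that
\begin{enumerate}
\item $H$ is very ample with $H^n\le v$, and $H+L$ and $H-L$ are nef;
\item there are a power $q_0>1$ of $p$, a line bundle $\calM$, and a surjection of $\calO_X$-modules $\phi\colon F_{q_0*}\calM\to\calO_X$; and
\item the class $\frac{1}{q_0-1}\calM-aL$ is nef for some real number $a$ with $|a|\le c$.
\end{enumerate}
If $L+\epsilon H$ is nef, then $L$ is nef.
\end{theorem}

Suppose that (1)--(3) hold and that $L$ is not nef. Let $s>0$ be the least real number for which
\[
N=L+sH
\]
is nef. We must bound $s$ from below in terms of $n,v,c$, so we may assume $s\le1/(8n)$.

\begin{notation}
\label{not:setup}
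Set
\[
r=n+v\,,\qquad c_1=\max\{c,8n\}\,,\qquad c_2=nc_1+1\,.
\]
A nondegenerate variety of dimension $n$ and degree at most $v$ lies in a projective space of dimension at most $r$. So the maximal ideal of each local ring of $X$ has at most $r$ generators. Consequently, if $\frakp$ is the ideal sheaf of a subvariety $W$, then
\begin{equation}
\label{eq:pigeon}
\frakp^{rq}\subseteq\frakp^{[q]}\qquad\text{ at the generic point of }W\,.
\end{equation}
From now on $q$ runs over the powers of $q_0$. Iterating $\phi$ gives surjections
\[
\phi_q\colon F_{q*}\calM_q\to\calO_X\,,\qquad\text{ where }\calM_q=\calM^{\otimes(q-1)/(q_0-1)}\,.
\]
For an ideal sheaf $\frakc$, we abbreviate $\phi_q(F_{q*}(\frakc\calM_q))$ to $\phi_q(\frakc)$.

The $\RR$-divisor $N$ is nef and not ample. Its augmented base locus is therefore nonempty, and equals the stable base locus of $L+s_1H$ for every rational $s_1<s$ close to $s$. Fix such an $s_1$ with $s-s_1\le s^2$. Let $\frakb$ be the base ideal of a sufficiently divisible multiple of $L+s_1H$, and let $Z$ be an irreducible component of $V(\frakb)$. The augmented base locus of a nef $\RR$-divisor is the union of the positive-dimensional subvarieties on which the divisor is not big \cite[Theorem~1.4]{Birkar:locus}. Hence $d=\dim Z$ is positive, and $N^d\cdot Z=0$.

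Let $\nu\colon\bar{Z}\to Z\subseteq X$ be the normalization. Polarize $\bar{Z}$ by $P=\nu^*(N+\delta H)$, where $\delta>0$ and $s+\delta$ is rational, and scale $\deg$ so that $\deg H=1$. Compare the binomial expansions of $N\cdot P^{d-1}$ and $H\cdot P^{d-1}$ term by term. All terms are nonnegative and $N^d\cdot Z=0$, so $0\le\deg N\le d\delta$. We fix $\delta$ small enough that
\begin{equation}
\label{eq:degL}
-s\le\deg L\le-s_1\,.
\end{equation}

For a coherent sheaf $\calG$ on $X$, set $\ell(\calG)=\ell(\nu^*\calG)$. Since $\nu^*$ is right exact and respects tensor products, Lemma~\ref{lem:slopes}~(2)--(4) hold for sheaves on $X$, where ``generically'' refers to the generic point of $Z$. The ideal $\frakb$ is a quotient of a sum of copies of a negative multiple of $L+s_1H$. Thus \eqref{eq:degL} and hypothesis (3) give
\begin{equation}
\label{eq:bM}
\ell(\frakb)\ge0\qquad\text{ and }\qquad\ell(\calM_q)\ge-(q-1)cs\,.
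\end{equation}
Finally, let $\frakd\subseteq\calO_{\bar{Z}}$ be the conductor. For a coherent $\calO_Z$-module $\calG$, multiplication defines a map
\begin{equation}
\label{eq:conductor}
\nu_*(\frakd\otimes\nu^*\calG)=\nu_*\frakd\otimes\calG\to\calG\,,
\end{equation}
which is an isomorphism at the generic point of $Z$.
\end{notation}

We begin with a version of the cutting procedure of \cite{CTX}.

\begin{lemma}
\label{lem:cut}
Let $\fraka\subseteq\calO_X$ be an ideal sheaf, and $W$ an irreducible component of $V(\fraka)$, with ideal sheaf $\frakp$. There is an integer $u_0$ such that, for each $q$, some ideal
\[
\frakc_q=\fraka^i\frakp^u\qquad\text{ with }\ 0\le i\le rq\ \text{ and }\ 0\le u\le u_0
\]
satisfies $\phi_q(\frakc_q)\not\subseteq\frakp$ and $\phi_q(\frakp\frakc_q)\subseteq\frakp$. Hence $\phi_q$ induces a nonzero map
\[
\psi_q\colon F_{q*}\calG_q\to\calO_W\,,\qquad\text{ where }\calG_q=\frakc_q\calM_q/\frakp\frakc_q\calM_q\,.
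\]
\end{lemma}

\begin{proof}
Containment in $\frakp$ can be tested at the generic point of $W$. At this point, $\frakp^{u_0}\subseteq\fraka\subseteq\frakp$ for some $u_0\ge1$. We have $\phi_q(\calO_X)=\calO_X$, while $\phi_q(\fraka^{rq})\subseteq\frakp$ by \eqref{eq:pigeon}. Take the largest $i$ with $\phi_q(\fraka^i)\not\subseteq\frakp$, and then the largest $u$ with $\phi_q(\fraka^i\frakp^u)\not\subseteq\frakp$. The maximality of $i$ forces $u<u_0$.
\end{proof}

The degree of $Z$ is not known to be bounded. Nonetheless, its cotangent sheaf is controlled on the scale of $s$:

\begin{lemma}
\label{lem:omega}
One has $\ell(\Omega_{\bar{Z}})\ge-c_1s$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cut} to $\frakb$ and $Z$, and set $\calG_q'=\frakd\otimes\nu^*\calG_q$. By \eqref{eq:bM} and Lemma~\ref{lem:slopes}, there is a constant $C$, independent of $q$, with
\[
\ell(\calG_q')\ge-(q-1)cs-C\,.
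\]
Composing \eqref{eq:conductor} with $\psi_q$ gives a nonzero map $F_{q*}\calG_q'\to\calO_{\bar{Z}}$. It is $\calO_{\bar{Z}}$-linear, since it is so generically and its target is torsion-free. By duality for $F_q$, it corresponds to a nonzero map $\calG_q'\to\omega_{\bar{Z}}^{1-q}$ on the smooth locus of $\bar{Z}$. Hence $\ell(\calG_q')\le(1-q)\deg K_{\bar{Z}}$. Letting $q$ tend to infinity, we get
\[
\deg K_{\bar{Z}}\le cs\,.
\]

Let $j$ be the integer with $js<1\le(j+1)s$. The Cartier divisor
\[
M=jL+H=jN+(1-js)H
\]
is ample, and \eqref{eq:degL} gives $\deg M\le(1-js)+j(s-s_1)\le2s$. Now apply Proposition~\ref{prop:cotangent} to $\bar{Z}$ and $\nu^*M$.
\end{proof}

\begin{proposition}
\label{prop:push}
For all $q\gg0$, every coherent sheaf $\calG$ on $X$ satisfies
\[
\ell(F_{q*}\calG)\ge\ell(\calG)/q-c_2s\,.
\]
The lower bound on $q$ does not depend on $\calG$.
\end{proposition}

\begin{proof}
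First let $\calG'$ be a coherent sheaf on $\bar{Z}$. On the smooth locus, filter $F_q^*F_{q*}\calG'$ by the powers of the ideal of the diagonal, as in \cite{Sun}. The successive quotients are images of $\Omega_{\bar{Z}}^{\otimes i}\otimes\calG'$ for $0\le i\le d(q-1)$. By Lemmas~\ref{lem:slopes} and~\ref{lem:omega},
\[
\ell(F_{q*}\calG')\ge\ell(\calG')/q-nc_1s\,.
\]

Next let $\calG$ be an $\calO_Z$-module, and take $\calG'=\frakd\otimes\nu^*\calG$. By \eqref{eq:conductor}, there is a generically surjective map $\nu_*F_{q*}\calG'\to F_{q*}\calG$. Moreover, $\nu^*\nu_*F_{q*}\calG'\to F_{q*}\calG'$ is surjective with torsion kernel. It follows that
\begin{equation}
\label{eq:onZ}
\ell(F_{q*}\calG)\ \ge\ \ell(F_{q*}\calG')\ \ge\ \big(\ell(\calG)+\ell(\frakd)\big)/q-nc_1s\,.
\end{equation}

Now let $\calG$ be arbitrary. Write $\frakq$ for the ideal sheaf of $Z$, and choose $u_0$ with $\frakq^{u_0}\subseteq\frakb$ at the generic point of $Z$. At this point $F_{q*}(\frakb^{rq}\calG)\subseteq\frakq\,F_{q*}\calG$, by \eqref{eq:pigeon}. Therefore $F_{q*}\calG$ and $F_{q*}(\calG/\frakb^{rq}\calG)$ have the same pullback to $\bar{Z}$ modulo torsion. Filter $\calG/\frakb^{rq}\calG$ by the images of
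\[
(\frakb^i\frakq^u+\frakb^{i+1})\,\calG\qquad\text{ for }\ 0\le i<rq\ \text{ and }\ 0\le u\le u_0\,.
\]
Each successive quotient $\calQ$ either vanishes at the generic point of $Z$, in which case $\ell(F_{q*}\calQ)=\infty$, or is an $\calO_Z$-module and a quotient of some $\frakb^{\otimes i}\otimes\frakq^u\otimes\calG$. In the second case, since $\ell(\frakb)\ge0$, inequality \eqref{eq:onZ} gives
\[
\ell(F_{q*}\calQ)\ge\big(\ell(\calG)-C\big)/q-nc_1s\,,\qquad\text{ where }-C=\ell(\frakd)+\min_{u\le u_0}\ell(\frakq^u)\,.
\]
As $F_{q*}$ is exact, the same bound holds for $\ell(F_{q*}\calG)$. It remains to take $q\ge C/s$.
\end{proof}

On a subvariety of bounded degree, $L+xH$ stays big for $x$ somewhat below $s$. Fix a rational number $s_2$ with
\[
\frac{s}{4n}<s-s_2<\frac{s}{2n}\,.
\]

\begin{lemma}
\label{lem:big}
One has $\deg(L+s_2H)\le-s/(8n)$. On the other hand, if $W\subseteq X$ is a subvariety of dimension $m\ge1$ with $2^n(H^m\cdot W)\,s\le1/3$, then $L+s_2H$ is big on $W$.
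\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:degL}, since $s-s_1\le s^2\le s/(8n)$.

For the second, consider the nonzero polynomial with integer coefficients
\[
f(x)=(L+xH)^m\cdot W=\sum_ia_ix^i\,.
\]
Writing $L$ and $H$ as half the difference and half the sum of the nef divisors $H\pm L$, we see that $|L^iH^{m-i}\cdot W|\le H^m\cdot W$. Thus $s\sum|a_i|\le1/3$. If $a_k$ is the lowest nonzero coefficient, then
\[
|f(s)-a_ks^k|\le s^k/3\qquad\text{ and }\qquad|sf'(s)-ka_ks^k|\le ns^k/3\,.
\]
Since $N$ is nef, $f(s)\ge0$, and so $a_k\ge1$. Consequently $f(s)\ge\frac23a_ks^k>0$, and $sf'(s)\le\frac43na_ks^k\le2nf(s)$. Hence $f(s)>(s-s_2)f'(s)$. For rational $x>s$ close to $s$, the ample $\QQ$-divisors $D=L+xH$ and $E=(x-s_2)H$ therefore satisfy
\[
D^m\cdot W>m\,D^{m-1}\cdot E\cdot W\,.
\]
This inequality implies that $D-E$ is big on $W$, by Siu's criterion \cite[Theorem~2.2.15]{Lazarsfeld}, whose proof is valid in any characteristic.
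\end{proof}

We now keep track of slopes and of degrees of generators together. For an integer $b\ge0$, say that a coherent sheaf $\calG$ on $X$ has \emph{size at most} $b$ if
\[
\ell(\calG)\ge-bs\qquad\text{ and }\qquad\calG(bH)\text{ is globally generated.}
\]
Every coherent sheaf has finite size. A bound on size passes to quotients and to finite direct sums, and bounds add under tensor products.

\begin{lemma}
\label{lem:size}
The following hold for all $q\gg0$.
\begin{enumerate}
\item The sheaf $\calM_q$ has size at most $(c+1)q$.
\item If $\calG$ has size at most $bq$, then $F_{q*}\calG$ has size at most $b+c_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds on $\ell$ are \eqref{eq:bM} and Proposition~\ref{prop:push}. By hypotheses (1) and (3) of the theorem, $\calM((c+1)(q_0-1)H)$ is ample. Its high powers are globally generated, which proves (1).

In (2), the sheaf $F_{q*}\calG$ is a quotient of a sum of copies of $(F_{q*}\calO_X)(-bH)$. For $q\gg0$, Serre vanishing gives $H^i(X,\calO_X(q(n+1-i)H))=0$ for $1\le i\le n$. So $(F_{q*}\calO_X)((n+1)H)$ is $0$-regular, and hence globally generated. Since $c_2\ge n+1$, this proves (2).
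\end{proof}

The following proposition is the inductive step. For a positive integer $b$, set
\[
b_1=rb+c+2\,,\qquad t=8n(b_1+c_2+1)\,,\qquad\beta(b)=b_1+(3t+1)+c_2\,.
\]
The function $\beta$ depends only on $n,v,c$, and $\beta(b)\ge b$.

\begin{proposition}
\label{prop:step}
Let $b$ be a positive integer with $2^nb^nv\,s\le1/3$. Let $\fraka\subseteq\calO_X$ be an ideal sheaf of size at most $b$, and $W$ an irreducible component of $V(\fraka)$ that contains $Z$. Then there is an ideal sheaf $\fraka_W\subseteq\calO_X$, of size at most $\beta(b)$, that vanishes on $Z$ but not on $W$.
\end{proposition}

\begin{proof}
Since $\fraka(bH)$ is globally generated, $W$ is obtained from $X$ by repeatedly cutting with a member of $|bH|$ and passing to an irreducible component. So $W$ has degree at most $b^nv$. By Lemma~\ref{lem:big}, there is a nonzero section $\sigma$ of $g(L+s_2H)$ on $W$, for some positive integer $g$ with $gs_2\in\ZZ$.

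Let $\frakp$ be the ideal sheaf of $W$, and take $\frakc_q$, $\calG_q$, and $\psi_q$ as in Lemma~\ref{lem:cut}. Throughout, $q$ is sufficiently large. The finitely many sheaves $\frakp^u$, for $u\le u_0$, then have size at most $q$. By Lemma~\ref{lem:size}~(1), the sheaf $\frakc_q\calM_q$ and its quotient $\calG_q$ have size at most $b_1q$.

Set $j=\lceil tq/g\rceil$, and let $\calD\subseteq\calO_W$ be the ideal sheaf defined by $\sigma^j$, so that $\calD\cong\calO_W(-jg(L+s_2H))$. By Lemma~\ref{lem:big},
\begin{equation}
\label{eq:D}
\ell(\calD)\ \ge\ \frac{tqs}{8n}\ =\ (b_1+c_2+1)\,qs\,.
\end{equation}
The $\QQ$-divisor $3H-(L+s_2H)$ is ample and $3jg\le(3t+1)q$, so $\calD((3t+1)qH)$ is globally generated. Let $\frakf\subseteq\calO_X$ be the preimage of $\calD$, and consider the exact sequence
\[
0\to\frakp\to\frakf\to\calD\to0\,.
\]
The sheaf $\frakp$ has size at most $q$, and $H^1(X,\frakp((3t+1)qH))=0$. It follows that $\frakf$ has size at most $(3t+1)q$. Define
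\[
\fraka_W=\phi_q(\frakf\,\frakc_q)\,.
\]
By Lemma~\ref{lem:size}~(2), this ideal has size at most $\beta(b)$.

The image of $\fraka_W$ in $\calO_W$ is
\[
\fraka_W\calO_W=\psi_q\big(F_{q*}(\calD\,\calG_q)\big)\,.
\]
It is nonzero, because $\psi_q$ is nonzero and $\calD$ is the unit ideal at the generic point of $W$. It is also a quotient of $F_{q*}(\calD\otimes\calG_q)$. So Proposition~\ref{prop:push} and \eqref{eq:D} give
\[
\ell(\fraka_W\calO_W)\ \ge\ (b_1+c_2+1)s-b_1s-c_2s\ >\ 0\,.
\]
By Lemma~\ref{lem:slopes}~(1), the natural map $\nu^*(\fraka_W\calO_W)\to\calO_{\bar{Z}}$ is zero. In other words, $\fraka_W$ vanishes on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Define $\beta_0=1$ and $\beta_{k+1}=\beta(\beta_k)$, and set
\[
\epsilon=\min\left\{\frac{1}{8n}\,,\ \frac{1}{3\cdot2^n\beta_n^nv}\right\}.
\]
Suppose that $L+\epsilon H$ is nef and $L$ is not, so that $0<s\le\epsilon$. For $0\le k\le n$, we construct an ideal sheaf $\fraka_k$ of size at most $\beta_k$ that vanishes on $Z$, such that every irreducible component of $V(\fraka_k)$ containing $Z$ has dimension at most $n-k$.

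Take $\fraka_0=0$. Given $\fraka_k$ with $k<n$, apply Proposition~\ref{prop:step} to each irreducible component $W$ of $V(\fraka_k)$ that contains $Z$, and set
\[
\fraka_{k+1}=\fraka_k+\sum_W\fraka_W\,.
\]
This ideal has size at most $\beta_{k+1}$ and vanishes on $Z$. A component of $V(\fraka_{k+1})$ that contains $Z$ lies in one of the varieties $W$, and is different from it since $\fraka_W$ does not vanish on $W$. This completes the construction.

For $k=n$ we conclude that $\dim Z\le0$, whereas $Z$ has positive dimension. This contradiction proves the theorem.
\end{proof}

\end{document}
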